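\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{mathtools,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\bS}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\eee}{{\rm e}}
\newcommand{\Hp}{H^{\rm per}_\xi}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title{\bfseries The neighbourliness threshold\\ of random cones and polytopes}
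\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $C_n$ be the cone generated by $n$ independent uniform points on the $d$-dimensional half-sphere, and let $\nu(C_n)$ be the largest $k$ such that any $k$ of the points span a face. We prove that $\nu(C_n)/d$ converges in probability as $d/n\to\delta\in(0,1)$, and we identify the limit by a variational formula of Parisi type. We do the same for Gaussian polytopes, beta$'$ polytopes, Gaussian cones and symmetric Gaussian polytopes. This determines the strong thresholds, for which Donoho and Tanner obtained lower bounds, and with them the number of Gaussian measurements at which $\ell_1$-minimization starts to recover all sparse vectors. We also show that the constant $2\eee$ in the Donoho--Tanner bounds for $\delta\to0$ is sharp. One half of the formula comes from a hierarchical version of Gordon's escape theorem for arbitrary non-convex sets. The other half comes from a cavity argument in the Gale dual.
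\end{abstract}

\tableofcontents

\section{Introduction}

A polytope is $k$-neighbourly if any $k$ of its vertices span a face. Gale~\cite{Gale} suggested in 1956 that neighbourliness should be common among random polytopes of high dimension. The quantitative form of his question is this: given $n$ random points in dimension $d$, up to which $k$ is the number of faces with $k$ vertices equal to $\binom nk$?

For the classical models the \emph{expected} face numbers are well understood. The cone generated by random points on a half-sphere was introduced by B\'ar\'any, Hug, Reitzner and Schneider~\cite{BHRS}. Kabluchko, Marynych, Temesvari and Th\"ale~\cite{KMTT}, whose paper is our starting point, found the limit of its $f$-vector in fixed dimension and linked its expected face numbers to Grassmann angles. Exact formulae for all expected face numbers followed in~\cite{KTZ,Kab20}.

In high dimensions, Donoho~\cite{Don} and Donoho and Tanner~\cite{DT05,DT09,DT10} analysed the expected face numbers of Gaussian polytopes and cones when $k$, $d$ and $n$ grow proportionally; see also~\cite{GKT,HS}. Two thresholds appear. Below the \emph{weak} threshold, most $k$-subsets span faces. Whether one given subset does so depends on whether a random subspace meets a convex cone, and this is decided by the conic intrinsic volumes~\cite{ALMT}; see~\cite{FW,Kab26} for the latest results on them. Below the \emph{strong} threshold, all $k$-subsets span faces. Now the subspace must avoid a union of exponentially many convex cones, and the expected $f$-vector gives only a union bound. The well-known strong threshold curves of Donoho and Tanner are lower bounds obtained in this way. Stojnic~\cite{Sto13} improved them in part of the parameter range. To our knowledge, the true thresholds have not been determined, and it has not been shown that they exist.

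We prove that the strong thresholds exist and give their values. Theorem~\ref{thm:main} covers the half-sphere model, Gaussian and beta$'$ polytopes, and Gaussian cones. Theorem~\ref{thm:sym} covers symmetric Gaussian polytopes, and so gives the threshold for uniform sparse recovery by $\ell_1$-minimization. The answers are variational problems, which we do not solve in closed form. For $d/n$ small, Theorem~\ref{thm:2e} shows that Gaussian polytopes are about $d/(2\eee\log(n/d))$-neighbourly and no more. Theorem~\ref{thm:escape} is a criterion for a random subspace to miss an arbitrary set.

The form of the answer comes from spin glass theory. In the Gale dual, our problem is a constrained version of minimizing the number of errors of a spherical perceptron above its capacity. Physicists have studied that problem by the replica method~\cite{GD,GR}, and related predictions appear in~\cite{MZ,Sto23}. The convex regime, which does not include ours, was treated rigorously in~\cite{ST}. We recall that a formula for the positive-temperature free energy of the spherical perceptron was announced in a 2026 preprint of OpenAI. We have not been able to consult it and do not use it. We claim no priority for such a formula, from which the unconstrained case $a=0$ of Theorem~\ref{thm:main} may be deducible.

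Our proofs use Guerra's interpolation~\cite{Guerra}, the cavity scheme of Aizenman, Sims and Starr~\cite{ASS}, and Panchenko's ultrametricity theorem~\cite{PanU}. Combining interpolation with the Ghirlanda--Guerra identities to get one-sided bounds in non-convex models is also the approach of Mourrat~\cite{Mou}. The argument closes because we prove the two bounds on opposite sides of Gale duality: the random subspace is a kernel in one and a range in the other. An exact Gaussian identity shows that the two bounds coincide.

\medbreak
Section~\ref{sec:results} states the results and Section~\ref{sec:background} lists the known facts we need. The two bounds are established in Sections~\ref{sec:escape} and~\ref{sec:cavity} and combined in Section~\ref{sec:thresholds}. Two auxiliary lemmas are deferred to Section~\ref{sec:aux}.

\section{Main results}\label{sec:results}

\subsection{The random cones and polytopes}

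Throughout, $n\to\infty$ and $d/n\to\delta\in(0,1)$. We put $\kappa:=1-\delta$. Let $X_1,\ldots,X_n$ be independent standard Gaussian vectors in $\R^d$, and let $A$ be the $d\times n$ matrix with these columns. Let $a\geq0$ be a random variable with $\E a^4<\infty$, and let $a_1,a_2,\ldots$ be independent copies of it, independent of $A$. Consider
$$
C_n:=\pos\{(a_1,X_1),\ldots,(a_n,X_n)\}\subset\R^{d+1}.
$$
If $a>0$, the section of $C_n$ at height $1$ is the polytope $\conv\{X_1/a_1,\ldots,X_n/a_n\}$. With $Z$ standard normal, the main examples are as follows.
\begin{itemize}
\item For $a=|Z|$, the cone is generated by $n$ uniform points on the half-sphere $\bS^d_+$.
\item For $a=1$, the section is the Gaussian polytope.
\item If $a$ has the $\chi$-distribution with $\alpha$ degrees of freedom, the section is the beta$'$ polytope whose points have density proportional to $(1+\|x\|^2)^{-(d+\alpha)/2}$.
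\item For $a=0$, we get the Gaussian cone $\pos\{X_1,\ldots,X_n\}$.
\end{itemize}
We say that $F\subset\{1,\ldots,n\}$ \emph{spans a face} if some linear functional vanishes on the generators indexed by $F$ and is positive on the others. The \emph{neighbourliness} $\nu(C_n)$ is the largest $k\geq-1$ such that every $F$ with $|F|\leq k$ spans a face.

For the symmetric Gaussian polytope $Q_n:=\conv\{\pm X_1,\ldots,\pm X_n\}$, let $\nu(Q_n)$ be the largest $k$ such that any $k$ of the points $\pm X_i$ with distinct indices form the vertex set of a face.

\subsection{The variational formula}

A \emph{profile} is a step function $\gamma$ on $[0,1)$ with value $\gamma_l$ on $[q_{l-1},q_l)$, where
$$
0=q_0<\ldots<q_r=1,\qquad 0<\gamma_1<\ldots<\gamma_r,\qquad r\in\N.
$$
For a function $F$ of independent random elements $Y_1,\ldots,Y_r$, define the \emph{nested mean} $\E^\gamma F:=F_0$ by
$$
F_r:=F,\qquad F_{l-1}:=\frac1{\gamma_l}\log\E_{Y_l}\exp(\gamma_lF_l).
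$$
The nested mean is monotone and convex, commutes with the addition of constants, and is additive over functions of independent families of variables. For $f:\R\to\R$ put
$$
V_\gamma f:=\E^\gamma f(Y_1+\ldots+Y_r),\qquad Y_l\sim N(0,q_l-q_{l-1}).
$$
Equivalently, $V_\gamma f=\Phi(0,0)$, where $\Phi$ solves the Parisi equation $\Phi_q+\frac12(\Phi_{yy}+\gamma\Phi_y^2)=0$ with $\Phi(1,\cdot)=f$. Note that $V_\gamma(\beta f)=\beta V_{\beta\gamma}f$ for $\beta>0$. For $c>0$ let
$$
\Delta(q):=c+\int_q^1\gamma(s)\,\dd s,\qquad
J(\gamma,c):=\frac12\int_0^1\frac{\dd q}{\Delta(q)},\qquad
f^c(y):=\sup_{x\in\R}\Big(f(x)-\frac{(x-y)^2}{2c}\Big).
$$
Given a family of functions $u=(u_\mu)_{\mu\in\R}$, define
\begin{equation}\label{eq:P}
P(u,\delta):=\inf_{\gamma,\ c>0,\ \lambda\in\R}\Big\{\E_a V_\gamma\big((u_{\lambda a})^c\big)+(1-\delta)J(\gamma,c)\Big\}.
\end{equation}

\begin{theorem}\label{thm:main}
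Let $u_\mu(x):=\ind_{\{x\geq0\}}+\mu x$. Then, in probability,
$$
\frac{\nu(C_n)}d\longrightarrow\rho_a(\delta):=\frac{1-P(u,\delta)}{\delta}.
$$
\end{theorem}

\begin{theorem}\label{thm:sym}
Let $u^\pm_\mu(x):=\max\{1-\mu|x|,\mu|x|\}$ and take $a=1$ in~\eqref{eq:P}. Then, in probability,
$$
\frac{\nu(Q_n)}d\longrightarrow\rho^\pm(\delta):=\frac{1-P(u^\pm,\delta)}{\delta}.
$$
\end{theorem}

Neighbourliness of $Q_n$ is equivalent to uniform sparse recovery~\cite[Chapter~4]{FR}, so we obtain the following.

\begin{corollary}
Let $k/d\to\rho$. Consider the event that every $x\in\R^n$ with at most $k$ non-zero coordinates is the unique minimizer of $\|z\|_1$ subject to $Az=Ax$. Its probability tends to $1$ if $\rho<\rho^\pm(\delta)$ and to $0$ if $\rho>\rho^\pm(\delta)$.
\end{corollary}

\begin{remark}\label{rem:positive}
Let $\gamma\downarrow0$ and $\lambda=t/c$ in Theorem~\ref{thm:main}. This gives
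$$
2c\,\delta\rho_a(\delta)\geq\E\min\{2c,(Z+ta)_-^2\}-t^2\E a^2-\kappa .
$$
As $c\to\infty$, the right-hand side tends to $\delta-\E(Z+ta)_+^2$. Hence $\rho_a(\delta)>0$ for all $\delta$ if $a>0$ almost surely, and $\rho_0(\delta)>0$ for $\delta>1/2$.
\end{remark}

\begin{remark}
The expected $f$-vector can give the wrong threshold. Take $a=0$ and $\delta>1/2$, put $r_*:=\delta\rho_0(\delta)$, and let $M_k$ be the expected number of $k$-subsets that do not span a face. By the criterion in Section~\ref{subsec:gale}, if $F\cup\{i\}$ does not span a face, then $F$ does not span one either before or after $X_i$ is replaced by $-X_i$. Therefore $M_{k+1}\leq(2n/k)M_k$. With high probability some set of size $(r_*+\eps)n$ fails to span a face, and then so do its supersets. Counting those of size $(r_*+2\eps)n$, we find for small $\eps$ and $k=\lfloor(r_*-\eps)n\rfloor$ that
$$
M_k\geq\exp\{\eps n(\log(1/\eps)-O(1))\}.
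$$
Thus $M_k$ is exponentially large, although with high probability no such face is missing.
\end{remark}

\subsection{The constant \texorpdfstring{$2\eee$}{2e}}

Donoho and Tanner~\cite{DT09} showed that their lower bounds for the Gaussian polytope and the symmetric Gaussian polytope are both asymptotic to $1/(2\eee\log(1/\delta))$ as $\delta\to0$. We prove the matching upper bound.

\begin{theorem}\label{thm:2e}
As $\delta\to0$,
$$
\rho_1(\delta)\sim\rho^\pm(\delta)\sim\frac1{2\eee\log(1/\delta)}.
$$
\end{theorem}

\subsection{Escape from non-convex sets}

Given $\gamma$ and $c$, put $\tau(q):=\int_0^q\Delta(s)^{-2}\dd s$. The \emph{hierarchical width} of a non-empty bounded set $T\subset\R^n$ is
\begin{equation}\label{eq:width}
w_{\gamma,c}(T):=\E^\gamma\sup_{x\in T}\,(Y_1+\ldots+Y_r)\cdot x,\qquad Y_l\sim N\big(0,(\tau(q_l)-\tau(q_{l-1}))I_n\big).
\end{equation}

\begin{theorem}\label{thm:escape}
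Let $T_n\subset\sqrt d\,\bS^{n-1}$ be non-empty compact sets. If, for some profile $\gamma$ and some $c>0$,
$$
\limsup_{n\to\infty}\frac{w_{\gamma,c}(T_n)}d<J(\gamma,c)+\frac1{2c},
$$
then $\P(\ker A\cap T_n\neq\varnothing)\to0$.
\end{theorem}

For $\gamma\downarrow0$ the hypothesis says that the Gaussian width of $T_n/\sqrt d$ is asymptotically smaller than $\sqrt d$, which is Gordon's condition~\cite{Gordon}. Constant profiles correspond to the exponential comparison used in~\cite{Sto13}.

\section{Background material}\label{sec:background}

We write $x\cdot y$ for the scalar product and reserve angle brackets for averages with respect to random probability measures. ``With high probability'' means with probability tending to $1$.

\subsection{Gale duality}\label{subsec:gale}

By Motzkin's transposition theorem, $F$ fails to span a face of $C_n$ if and only if there is a linear relation $\sum x_i(a_i,X_i)=0$ whose coefficients outside $F$ are non-negative and not all zero. Any $d$ generators are almost surely linearly independent. Hence, for $d\geq2$ and $n\geq d+2$,
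\begin{equation}\label{eq:gale}
\nu(C_n)+1=\min\big\{\#\{i:x_i<0\}:\ x\in\ker A\setminus\{0\},\ \mathbf a\cdot x=0\big\},
\end{equation}
where $\mathbf a=(a_1,\ldots,a_n)$. The symmetric analogue is the null space property~\cite[Chapter~4]{FR}:
\begin{equation}\label{eq:nsp}
\nu(Q_n)+1=\min\big\{|S|:\ \|x_S\|_1\geq\|x_{S^c}\|_1\text{ for some }x\in\ker A\setminus\{0\}\big\}.
\end{equation}

Put $m:=n-d$. The subspace $\ker A$ has the same law as the range of an $n\times m$ standard Gaussian matrix $G$. We use the standard bounds $\E\|G\|^2=O(n)$ and, with high probability, $\|A\|\leq3\sqrt n$. By Kashin's theorem for random subspaces~\cite[Chapter~6]{Pisier} and the lower bound for the least singular value of $G$, there is $c_0=c_0(\delta)>0$ such that, with high probability,
\begin{equation}\label{eq:kashin}
\|G\theta\|_1\geq c_0n\qquad\text{for all }\theta\in\bS^{m-1}.
\end{equation}

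\subsection{Ruelle cascades}\label{subsec:cascades}

Let $\zeta$ be a profile with values $\zeta_1<\ldots<\zeta_r<1$. The associated Ruelle cascade is a random probability vector $(v_\alpha)$ indexed by the leaves $\alpha\in\N^r$ of the rooted tree of depth $r$. Let $\alpha\wedge\alpha'$ be the depth of the last common ancestor of two leaves. Attach independent marks to the non-root vertices, those at depth $l$ being copies of $Y_l$. Let $F_\alpha$ be the value of a function $F$ on the marks along the path to $\alpha$, where $\E|F|+\E\eee^F<\infty$. Then
\begin{equation}\label{eq:cascade}
\E\log\sum_\alpha v_\alpha\eee^{F_\alpha}=\E^\zeta F,\qquad
\E\big\langle\ind_{\{q_{\alpha\wedge\alpha'}\leq q\}}\big\rangle=\zeta(q),\quad q\in[0,1).
\end{equation}
Here $\alpha,\alpha'$ are sampled independently with weights proportional to $v_\alpha\eee^{F_\alpha}$. See~\cite[Theorems~2.9 and~4.4]{Pan}.

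\subsection{The Ghirlanda--Guerra identities}

Let $\Gamma$ be a random probability measure on the unit sphere of a Euclidean space. Let $\sigma^1,\sigma^2,\ldots$ be independent samples from it, with overlaps $R_{ij}:=\sigma^i\cdot\sigma^j$. Enumerate all triples $(k,p,f)$, where $k\geq2$, $p\geq1$ and $f$ is a monomial in $(R_{ij})_{i,j\leq k}$. Let $\mathfrak d(\Gamma)$ be the sum of the quantities
$$
\Big|\E\langle fR_{1,k+1}^p\rangle-\frac1k\E\langle f\rangle\E\langle R_{12}^p\rangle-\frac1k\sum_{j=2}^k\E\langle fR_{1j}^p\rangle\Big|,
$$
the $i$th triple having weight $2^{-i}$. We need two known results.

\begin{proposition}[{\cite{PanU}, \cite[Theorems 2.13--2.17]{Pan}}]\label{prop:GG}
Suppose that $\mathfrak d(\Gamma_i)\to0$ and that the overlap arrays of $\Gamma_i$ converge in law. Then the limit law of $R_{12}$ is supported on $[0,1]$. If profiles with values below $1$ converge in $L^1$ to its distribution function, then the arrays $(q_{\alpha^i\wedge\alpha^j})$ sampled from their cascades converge in law to the same limit array.
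\end{proposition}

Let $g_p$, $p\geq1$, be independent centred Gaussian fields on the sphere with covariances $(\sigma\cdot\sigma')^p$. For $\xi\in[0,3]^\N$ define the continuous field
$$
\Hp(\sigma):=n^{1/3}\sum_{p\geq1}2^{-p}\xi_pg_p(\sigma).
$$
We write $\E_\xi$ for the average over independent $\xi_p$, uniform on $[1,2]$. By Jensen's inequality, adding an independent $\Hp$ with such $\xi$ to the exponent of a partition function raises its expected logarithm by an amount in $[0,n^{2/3}]$.

\begin{proposition}[{\cite[Theorems 3.2 and 3.3]{Pan}}]\label{prop:pert}
Let $\mu$ be a random finite non-zero measure on the sphere, independent of the $g_p$. Suppose that $\Var\log\int\eee^{\Hp}\dd\mu\leq Cn$ for all $\xi\in[0,3]^\N$. Then the probability measure $\Gamma_\xi$ proportional to $\eee^{\Hp}\mu$ satisfies $\E_\xi\mathfrak d(\Gamma_\xi)\leq\eps_n$, where $\eps_n\to0$ depends only on $C$.
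\end{proposition}

In~\cite{Pan} this is formulated on the discrete cube. The proof uses only that all configurations have the same norm.

Finally, for an independent standard Gaussian vector $g$ and a function $f$ on $\R$, we put
$$
\Gamma[f]:=\E\log\big\langle\eee^{f(g\cdot\sigma)}\big\rangle .
$$
By Jensen's inequality, $\E f(Z)\leq\Gamma[f]\leq\log\E\eee^{f(Z)}$. Lemma~\ref{lem:cavity} below evaluates $\Gamma[f]$ when $\mathfrak d(\Gamma)$ is small.

\section{Proofs: The escape theorem}\label{sec:escape}

\begin{proof}[Proof of Theorem~\ref{thm:escape}]
We gradually replace a hierarchical Gaussian field by the rows of $A$.

\medskip\noindent\textsc{Step 1: The interpolation.}
Write $J=J(\gamma,c)$. Choose $\eps>0$ such that $w_{\gamma,c}(T_n)/d\leq J+1/(2c)-4\eps$ for large $n$, and then $c'>0$ with $c'\tau(1)/2\leq\eps$. Let $\cN$ be a maximal $\eta$-separated subset of $T_n/\sqrt d$, where $\eta:=\frac14\sqrt{c'\eps\delta}$. Since $|\cN|\leq(1+2/\eta)^n$, we can fix $\beta>\gamma_r$ with $\log|\cN|\leq\eps\beta d$. Put $b:=\beta/(2c')$.

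Let $(v_\alpha)$ be the cascade of the profile $\gamma/\beta$. Use marks distributed as in~\eqref{eq:width}, and let $Y_\alpha$ be their sum along the path to $\alpha$. Let $g^1,g^2,\ldots$ be standard Gaussian vectors in $\R^n$ and let $N_t$ be Poisson with mean $td$, everything being independent. For $t\in[0,1]$ define
$$
\cZ_t:=\sum_\alpha\sum_{\sigma\in\cN}v_\alpha\exp\Big(\beta\sqrt{(1-t)d}\;Y_\alpha\cdot\sigma-b\sum_{j\leq N_t}(g^j\cdot\sigma)^2+\Hp(\sigma)\Big)
$$
and $\psi(t):=\E\log\cZ_t$, where $\E$ includes $\E_\xi$. By~\eqref{eq:cascade},
\begin{equation}\label{eq:psi0}
\psi(0)\leq\beta w_{\gamma,c}(T_n)+\log|\cN|+n^{2/3}.
\end{equation}
Adding one vector $g^j$ changes the expected logarithm by at most $b$, and $\E|N_1-d|\leq\sqrt d$. Hence
\begin{equation}\label{eq:psi1}
\psi(1)\geq-b\,\E\min_{\sigma\in\cN}\|A\sigma\|^2-b\sqrt d.
\end{equation}

Let $(\alpha,\sigma)$ and $(\alpha',\sigma')$ be independent samples from the Gibbs measure of $\cZ_t$, and put $R:=\sigma\cdot\sigma'$ and $Q:=q_{\alpha\wedge\alpha'}$. Differentiating the Poisson probabilities and using Gaussian integration by parts, we get
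\begin{equation}\label{eq:derivative}
\frac{\psi'(t)}d=\E\log\big\langle\eee^{-b(g\cdot\sigma)^2}\big\rangle-\frac{\beta^2}2\E\big\langle\tau(1)-R\,\tau(Q)\big\rangle .
\end{equation}

\medskip\noindent\textsc{Step 2: The first term.}
Condition on $(v_\alpha)$. For fixed $\xi$, the variance of $\log\cZ_t$ is $O(n)$, uniformly in $t$, $\xi$ and $(v_\alpha)$. Indeed, by the Gaussian Poincar\'e inequality the Gaussian fields contribute at most $\beta^2d\tau(1)+3n^{2/3}$. Adding a vector $g$ changes $\log\cZ_t$ by at most $b\langle(g\cdot\sigma)^2\rangle$. So, by the Poincar\'e inequality for Poisson processes~\cite[Theorem~18.7]{LP}, the vectors $g^j$ contribute at most $3b^2d$.

Thus Proposition~\ref{prop:pert} and Lemma~\ref{lem:cavity} apply to the $\sigma$-marginal of the Gibbs measure. Together with Lemma~\ref{lem:gauss}(a), they show that the first term in~\eqref{eq:derivative}, given $(v_\alpha)$ and $\xi$, is approximated by
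$$
-\frac\beta2\int_0^1\frac{\dd q}{D(q)},\qquad D(q):=c'+\beta\,\E\big[\langle1-\max\{R,q\}\rangle\,\big|\,(v_\alpha),\xi\big].
$$
The $\E_\xi$-average of the error is $o(1)$, uniformly in $t$ and $(v_\alpha)$. Now use $1/D\geq2/\Delta-D/\Delta^2$. The right-hand side is affine in $D$, so the conditioning can be removed:
\begin{equation}\label{eq:first}
\E\log\big\langle\eee^{-b(g\cdot\sigma)^2}\big\rangle\leq-2\beta J+\frac{\beta c'\tau(1)}2+\frac{\beta^2}2\int_0^1\frac{\E\langle1-\max\{R,q\}\rangle}{\Delta(q)^2}\,\dd q+o(1).
\end{equation}

\medskip\noindent\textsc{Step 3: The second term.}
We have $\tau(1)-R\tau(Q)=\int_0^1(1-R\ind_{\{Q>q\}})\Delta(q)^{-2}\dd q$. Checking the cases $Q>q$ and $Q\leq q$ gives
$$
1-R\ind_{\{Q>q\}}\geq1-\max\{R,q\}+q\ind_{\{Q\leq q\}}.
$$
Apply~\eqref{eq:cascade} conditionally on $N_t$, the $g^j$ and $\Hp$. It yields $\E\langle\ind_{\{Q\leq q\}}\rangle=\gamma(q)/\beta$. Since $(1/\Delta)'=\gamma/\Delta^2$, integration by parts gives $\int_0^1q\gamma(q)\Delta(q)^{-2}\dd q=1/c-2J$. Therefore
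\begin{equation}\label{eq:second}
\frac{\beta^2}2\E\langle\tau(1)-R\tau(Q)\rangle\geq\frac{\beta^2}2\int_0^1\frac{\E\langle1-\max\{R,q\}\rangle}{\Delta(q)^2}\,\dd q+\beta\Big(\frac1{2c}-J\Big).
\end{equation}

\medskip\noindent\textsc{Step 4: Conclusion.}
The integrals in~\eqref{eq:first} and~\eqref{eq:second} cancel, which leaves
$$
\frac{\psi'(t)}{\beta d}\leq-J-\frac1{2c}+\eps+o(1).
$$
With~\eqref{eq:psi0} this gives $\psi(1)/(\beta d)\leq-2\eps+o(1)$. By~\eqref{eq:psi1},
$$
\E\min_{\sigma\in\cN}\|A\sigma\|^2\geq(4c'\eps-o(1))d.
$$
The function $A\mapsto\min_{\cN}\|A\sigma\|$ is $1$-Lipschitz, so its variance is at most $1$. With high probability it therefore exceeds $\sqrt{c'\eps d}$, which in turn exceeds $\eta\|A\|$. On this event $A$ does not vanish anywhere on $T_n$.
\end{proof}

\section{Proofs: The cavity bound in the Gale dual}\label{sec:cavity}

We now show that the range of $G$ contains vectors as good as~\eqref{eq:P} permits. To treat both theorems together, we give each coordinate a label $s\in\{0,1\}$.

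\begin{proposition}\label{prop:exist}
Let $h(s,y)\in[0,1]$ be $L$-Lipschitz in $y$, and let $\omega(s,y)$ be $1$-Lipschitz in $y$ with $\omega(s,0)=0$. Put
$$
u_\mu(y):=\max_{s\in\{0,1\}}\big(h(s,y)+\mu\,\omega(s,y)\big),
$$
and assume that $P:=P(u,\delta)\geq0$. For every $\eps\in(0,1/3)$, with high probability there are $\theta\in\bS^{m-1}$ and $s\in\{0,1\}^n$ such that $x=G\theta$ satisfies
$$
\sum_{i=1}^nh(s_i,x_i)\geq(P-3\eps)n,\qquad\Big|\sum_{i=1}^na_i\omega(s_i,x_i)\Big|\leq\eps n .
$$
\end{proposition}

\begin{proof}
We build $G$ by adding rows and columns, and bound the gain in free energy at each addition.

\medskip\noindent\textsc{Step 1: The systems.}
Let $\chi(z):=K(\sqrt{1+z^2}-1)$, with $K$ so large that $\chi(\eps)>2$. Then $|\chi'|\leq K$ and $0\leq\chi''\leq K$. Choose $c>0$ and then $\beta\geq1$ so that
\begin{equation}\label{eq:choices}
\frac c2\E\big(L+(K+1)a\big)^2\leq\frac\eps3,\qquad
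\frac12\log\Big(1+\frac\beta c\Big)+C_0\leq\frac{\eps\beta}3,\qquad\log2\leq\eps\beta,
\end{equation}
where $C_0$ is the absolute constant from Step~4. Constants $C$ may depend on these choices.

For $j\geq0$ and $l\geq1$, let $g^1,\ldots,g^j$ be independent standard Gaussian vectors in $\R^l$. For $\theta\in\bS^{l-1}$ and $s\in\{0,1\}^j$ put
$$
W:=\sum_{i\leq j}a_i\omega(s_i,g^i\cdot\theta),\qquad
H:=\sum_{i\leq j}h(s_i,g^i\cdot\theta)-n\chi(W/n),
$$
$$
\cZ_{j,l}:=\sum_s\int_{\bS^{l-1}}\exp\big(\beta H+\xi_0W+\Hp(\theta)\big)\,\dd\theta .
$$
Here $\dd\theta$ is the uniform probability measure, and $\xi_0$ is an extra parameter, uniform on $[0,n^{-1/8}]$. In this proof $\E_\xi$ also averages over $\xi_0$, whereas $\E$ keeps $\xi$ and $\xi_0$ fixed. Let $F(j,l):=\E_\xi\E\log\cZ_{j,l}$. Write $\langle\cdot\rangle$ for the Gibbs average and $\Gamma$ for the $\theta$-marginal of the Gibbs measure. All error terms in Steps~2--5 are uniform in $j,l\leq2n$.

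\medskip\noindent\textsc{Step 2: Concentration.}
Let $|\xi_0|\leq2$. Add a row $g$ with weight $a$, and write $y=g\cdot\theta$. By Jensen's inequality, $\log\cZ_{j,l}$ changes in absolute value by at most
$$
C+\log\langle\eee^{Ca|y|}\rangle\leq C'(1+a^2)+\log\langle\eee^{y^2/8}\rangle .
$$
This has a bounded second moment, because $\E a^4<\infty$. The Efron--Stein inequality for the rows and the Gaussian Poincar\'e inequality for $\Hp$ give
\begin{equation}\label{eq:var}
\Var\log\cZ_{j,l}\leq Cn .
\end{equation}
By Proposition~\ref{prop:pert}, $\E_\xi\mathfrak d(\Gamma)=o(1)$. We also claim that
\begin{equation}\label{eq:W}
\E_\xi\E\big\langle|W-\E\langle W\rangle|\big\rangle=o(n).
\end{equation}
Regard $\phi:=\log\cZ_{j,l}$ and $\bar\phi:=\E\phi$ as convex functions of $\xi_0$. Then $\phi'=\langle W\rangle$ and $\phi''=\langle(W-\langle W\rangle)^2\rangle$. The Cauchy--Schwarz inequality and the norm bound for Gaussian matrices give $\E\max|W|\leq Cn$, so $|\bar\phi'|\leq Cn$. The average of $\bar\phi''$ over $\xi_0$ is therefore $O(n^{9/8})=o(n^2)$. Moreover, convexity and~\eqref{eq:var} give, for $z=n^{-1/4}$,
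$$
\E|\phi'(\xi_0)-\bar\phi'(\xi_0)|\leq\bar\phi'(\xi_0+z)-\bar\phi'(\xi_0-z)+C\sqrt n/z .
$$
The average of the right-hand side over $\xi_0$ is $O(n^{7/8})$. This proves~\eqref{eq:W}.

\medskip\noindent\textsc{Step 3: Adding a row.}
Let $D(j,l):=F(j+1,l)-F(j,l)$. By Step~2, $|D(j,l)|\leq C$ for all $j,l$. Put
$$
\lambda:=\xi_0/\beta-\chi'(\E\langle W\rangle/n),
$$
so that $|\lambda|\leq K+1$. For the new row, keep only the label at which the maximum defining $u_{\lambda a}(y)$ is attained. By Taylor's formula, the exponent increases by at least $\beta u_{\lambda a}(y)-\mathcal E$, where
$$
\mathcal E:=\frac{\beta K}n\big(a|y|\,|W-\E\langle W\rangle|+a^2y^2\big).
$$
Write $f=\beta u_{\lambda a}$. Two applications of Jensen's inequality give
$$
\log\langle\eee^{f(y)-\mathcal E}\rangle\geq\log\langle\eee^{f(y)}\rangle-\langle\mathcal E\eee^{f(y)}\rangle\langle\eee^{-f(y)}\rangle .
$$
In the last product, integrate first over $g$ and then use~\eqref{eq:W}. Its mean is $o(1)$, uniformly for bounded $a$. Given $a$, both the expected increment and $\Gamma[f]$ are $O(1+a^2)$, so large values of $a$ are negligible. Hence
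\begin{equation}\label{eq:row}
D(j,l)\geq\E_\xi\E_a\Gamma[\beta u_{\lambda a}]-o(1).
\end{equation}

\medskip\noindent\textsc{Step 4: Adding a column.}
Let $l\geq2$, and let $p$ be the density of $\Gamma$ with respect to $\dd\theta$. It is positive and continuous. For an independent standard Gaussian vector $g\in\R^l$, let $\bar p(g)$ be the mean of $p$ over $\bS^{l-1}\cap g^\perp$. The restriction of the system $(j,l)$ to this subsphere has the law of the system $(j,l-1)$. Thus
\begin{equation}\label{eq:restrict}
F(j,l)-F(j,l-1)=-\E_\xi\E\log\bar p(g)\geq0,
\end{equation}
where the inequality holds because $\E_g\bar p(g)=1$.

Let $\varphi_t$ be the density of $N(0,t)$, and let $c_l$ be the density at $0$ of one coordinate of a uniform point of $\bS^{l-1}$. Then
$$
\lim_{t\downarrow0}\langle\varphi_t(g\cdot\theta)\rangle=c_l\,\bar p(g)/\|g\|.
$$
Since $c_l/\sqrt l$ is bounded away from $0$, we have $\E\log(\|g\|/c_l)\leq C_0$ for an absolute constant $C_0>0$. Write $g=\sqrt{1-\vartheta}\,g'+\sqrt\vartheta\,g''$, where $g',g''$ are independent standard Gaussian vectors and $\vartheta:=c/(c+\beta)$. By Fatou's lemma,
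$$
\E_{g''}\big[c_l\,\bar p(g)/\|g\|\big]\leq\big\langle\varphi_\vartheta(\sqrt{1-\vartheta}\,g'\cdot\theta)\big\rangle\leq\vartheta^{-1/2}\big\langle\eee^{f_0(g'\cdot\theta)}\big\rangle,\qquad f_0(y):=-\frac{\beta y^2}{2c}.
$$
Jensen's inequality in $g''$ now gives
\begin{equation}\label{eq:column}
F(j,l)-F(j,l-1)\geq B(j,l):=-\E_\xi\Gamma[f_0]-\frac12\log\Big(1+\frac\beta c\Big)-C_0 .
\end{equation}
We use the same definition of $B$ for $l=1$. Note that $|B(j,l)|\leq C$ for all $j,l$.

\medskip\noindent\textsc{Step 5: Combining the two increments.}
Apply Lemma~\ref{lem:cavity} to the family consisting of $f_0$ and the functions $\beta u_\mu$ with $\mu$ in a large bounded interval. As before, large values of $a$ are negligible. We obtain a single profile $\zeta$, depending on $j,l,\xi,\xi_0$ but not on the new weight $a$, with which both~\eqref{eq:row} and~\eqref{eq:column} can be evaluated. By Lemma~\ref{lem:gauss}(a) and~\eqref{eq:choices},
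$$
D(j,l)+\kappa B(j,l)\geq\beta\,\E_\xi\big[\E_aV_{\beta\zeta}(u_{\lambda a})+\kappa J(\beta\zeta,c)\big]-\frac{\eps\beta}3-o(1).
$$
The function $u_{\lambda a}$ is $(L+(K+1)a)$-Lipschitz, so $u_{\lambda a}\geq(u_{\lambda a})^c-\frac c2(L+(K+1)a)^2$. Using~\eqref{eq:choices} again and the definition of $P$, we get for large $n$
\begin{equation}\label{eq:combined}
D(j,l)+\kappa B(j,l)\geq\beta(P-\eps),\qquad j,l\leq2n .
\end{equation}

\medskip\noindent\textsc{Step 6: Summing the increments.}
Put $m':=m-n^{2/3}$. Let $N_t$ and $M_t$ be independent Poisson variables with means $tn$ and $tm'$, and set $\psi(t):=\E F(N_t,M_t+1)$. By~\eqref{eq:column},
$$
\psi'(t)\geq n\,\E D(N_t,M_t+1)+m'\,\E B(N_t,M_t+2).
$$
For fixed $t>0$, the total variation distance between $M_t$ and $M_t+1$ tends to $0$. Since $D$ and $B$ are bounded and $m'/n\to\kappa$, \eqref{eq:combined} implies $\liminf_n\psi'(t)/n\geq\beta(P-\eps)$. Also, $\psi'/n$ is bounded below and $\psi(0)\geq0$. By Fatou's lemma, $\psi(1)\geq\beta(P-\eps)n-o(n)$.

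By~\eqref{eq:restrict}, $F$ is non-decreasing in $l$. It is $C$-Lipschitz in $j$, and $|F(j,l)|\leq Cj+n^{2/3}$. As $\P(M_1+1>m)\to0$, it follows that
$$
F(n,m)\geq\psi(1)-o(n)\geq\beta(P-\eps)n-o(n).
$$
Let $\cZ$ be $\cZ_{n,m}$ with $\xi=0$ and $\xi_0=0$. Then $\E\log\cZ=F(n,m)+o(n)$. By~\eqref{eq:var}, $\log\cZ\geq\beta(P-2\eps)n$ with high probability. Since $\log\cZ\leq\beta\max H+n\log2$, some pair $(\theta,s)$ then has $H\geq(P-3\eps)n$. This gives the first assertion. It also forces $\chi(W/n)\leq2$, which gives the second.
\end{proof}

\section{Proofs: The thresholds}\label{sec:thresholds}

\subsection{Below the threshold}

We prove the lower bounds in Theorems~\ref{thm:main} and~\ref{thm:sym} together. Let $u$ be the relevant family, put $P=P(u,\delta)$, and let $k/n\to t<1-P$. Choose $\gamma,c,\lambda$ with
\begin{equation}\label{eq:test}
\E_aV_\gamma\big((u_{\lambda a})^c\big)+\kappa J<1-t,\qquad J=J(\gamma,c).
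\end{equation}
Condition on $a_1,a_2,\ldots$. For Theorem~\ref{thm:main}, let $T_n$ consist of all $x\in\sqrt d\,\bS^{n-1}$ with $\mathbf a\cdot x=0$ and at most $k$ negative coordinates. For Theorem~\ref{thm:sym}, let it consist of all $x\in\sqrt d\,\bS^{n-1}$ with $\|x_S\|_1\geq\|x_{S^c}\|_1$ for some $S$ of size at most $k$. We may assume that $T_n\neq\varnothing$. In both cases,
$$
\sum_{i=1}^nu_{\lambda a_i}(x_i)\geq n-k,\qquad x\in T_n .
$$
This is immediate in the first case. In the second, use $\lambda|x_i|$ on $S$ and $1-\lambda|x_i|$ off $S$ if $\lambda\geq0$, and note that $u^\pm_\lambda\geq1$ if $\lambda<0$.

Since $\|x\|^2=d$ on $T_n$, we have for every $Y\in\R^n$
$$
\sup_{x\in T_n}Y\cdot x\leq\sum_{i=1}^n\sup_{z\in\R}\Big(u_{\lambda a_i}(z)+zY(i)-\frac{z^2}{2c}\Big)-(n-k)+\frac d{2c},
$$
where $Y(i)$ is the $i$th coordinate. Taking nested means and using Lemma~\ref{lem:gauss}(c), we get
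$$
w_{\gamma,c}(T_n)-d\Big(J+\frac1{2c}\Big)\leq\sum_{i=1}^nV_\gamma\big((u_{\lambda a_i})^c\big)+(n-d)J-(n-k).
$$
By the law of large numbers and~\eqref{eq:test}, the right-hand side divided by $n$ almost surely has a negative limit. By Theorem~\ref{thm:escape}, $\ker A$ misses $T_n$ with high probability. By~\eqref{eq:gale} or~\eqref{eq:nsp}, the neighbourliness is then at least $k$.

\subsection{Above the threshold}

Both values $P$ lie in $[0,1]$. The lower bound follows from $V_\gamma f\geq\E f(Z)$, and the upper bound from $\lambda=0$ and $c\to\infty$. We replace $\ker A$ by the range of $G$.

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
We must show that $\nu(C_n)/n\leq1-P+o(1)$ in probability, and we may assume that $P>0$. For $b>0$, let $h$ be a Lipschitz function with $\ind_{[2b,\infty)}\leq h\leq\ind_{(b,\infty)}$. Let $P_b\geq0$ be the value~\eqref{eq:P} for the family $h(y)+\mu y$. We first show that
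\begin{equation}\label{eq:margin}
P_b\geq P-4b/\sqrt\kappa .
\end{equation}
Fix $\gamma,c,\lambda$. If $1/\Delta(0)>2/\kappa$, then $\kappa J>1\geq P$. As the other term in~\eqref{eq:P} is non-negative, such parameters satisfy the required bound.

Otherwise, let $\Lambda$ be the function from Lemma~\ref{lem:gauss}(b) with $f=\ind_{[0,\infty)}$. It takes values in $[0,1]$. The left-hand side of the identity in that lemma is convex in $\mu$, so $\Lambda(y)+y^2/(2\Delta(0))$ is convex in $y$. At a point where $\Lambda'(y)=p$, this gives
$$
1\geq\Lambda(y+p\Delta(0))-\Lambda(y)\geq p^2\Delta(0)/2.
$$
Hence $\Lambda$ is $(2/\sqrt\kappa)$-Lipschitz. By the same identity, replacing $\ind_{[0,\infty)}$ by $\ind_{[2b,\infty)}$ lowers the expression in~\eqref{eq:P} by at most $4b/\sqrt\kappa$. This proves~\eqref{eq:margin}.

Apply Proposition~\ref{prop:exist} with this $h$ and $\omega(s,y)=y$. With high probability, the range of $G$ contains a vector $x$ with $|\mathbf a\cdot x|\leq\eps n$ and with at least $(P_b-3\eps)n$ coordinates greater than $b$. If $a=0$ almost surely, put $x':=x$. Otherwise let $\Pi$ be the orthogonal projection onto the range of $G$. Then $\|\Pi\mathbf a\|^2/n\to\kappa\,\E a^2>0$ in probability, and we put
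$$
x':=x-\frac{\mathbf a\cdot x}{\|\Pi\mathbf a\|^2}\,\Pi\mathbf a .
$$
In both cases $x'$ lies in the range of $G$ and $\mathbf a\cdot x'=0$. With high probability $\|x'-x\|^2\leq C\eps^2n$, where $C$ depends only on $\delta$ and the law of $a$. So $x'$ has at least $(P_b-3\eps-C\eps^2/b^2)n$ positive coordinates. In particular, $x'\neq0$ if $b$ and $\eps/b$ are small. Use~\eqref{eq:gale} and~\eqref{eq:margin}, and let first $\eps\to0$ and then $b\to0$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:sym}]
Apply Proposition~\ref{prop:exist} with $a=1$, $h(s,y)=1-s$ and $\omega(s,y)=(2s-1)|y|$. The resulting family is $u^\pm$. With high probability we obtain $x=G\theta$ and $S=\{i:s_i=1\}$ such that
$$
|S|\leq(1-P+3\eps)n,\qquad\|x_S\|_1-\|x_{S^c}\|_1\geq-\eps n .
$$
By~\eqref{eq:kashin}, $x\neq0$, and if the last difference is negative, then $\|x_{S^c}\|_1\geq c_0n/2$. In that case move to $S$ the $\lceil\eps n/c_0\rceil$ indices of $S^c$ with the largest $|x_i|$, or all of $S^c$ if it has fewer elements. The difference becomes non-negative. By~\eqref{eq:nsp}, $\nu(Q_n)\leq(1-P+3\eps+\eps/c_0)n$, and $\eps$ is arbitrary.
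\end{proof}

\subsection{Proof of Theorem~\ref{thm:2e}}

The lower bounds are those of~\cite{DT09}. For the upper bounds, fix $b\in(1/\eee,1)$. Let $\delta$ be small and fixed, and put $L:=\log(1/\delta)$ and $k:=\lfloor bd/(2L)\rfloor$. We find $k$ of the points $X_i$ whose centroid lies in the interior of $\conv\{X_1,\ldots,X_n\}$. These points lie in no proper face of either polytope, so both thresholds are at most $b/(2L)$.

\medskip\noindent\textsc{Step 1: A short sum.}
Form $k$ disjoint groups of $N:=\lfloor n/(2k)\rfloor$ points. For small $\delta$ and large $n$ we have $N\geq\eee^L$, and hence $N^k\geq\eee^{d/(2\eee)}$. For each choice $\sigma$ of one point from every group, let $S_\sigma$ be the sum of the chosen points divided by $\sqrt k$. Let $E_\sigma$ be the event $\|S_\sigma\|^2\leq d/\eee$. By Cram\'er's theorem,
$$
\P(E_\sigma)=\exp\{-d/(2\eee)+o(d)\}.
$$
Suppose that $\sigma$ and $\sigma'$ agree in $\alpha k$ groups, and put $z:=(1-\alpha)/(1+\alpha)$. Apply Markov's inequality to $\exp\{-t(\|S_\sigma\|^2+\|S_{\sigma'}\|^2)/2\}$ with $t=(\eee-1)/(1+\alpha)$. This gives
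$$
\P(E_\sigma\cap E_{\sigma'})\leq\exp\Big\{-\frac d2\Big(\frac1\eee+f(z)\Big)\Big\},\qquad f(z):=\log(1+(\eee-1)z)-\Big(1-\frac1\eee\Big)z .
$$
Here $f(0)=0$, $f(1)=1/\eee$, and $f'(z)/(1-z)=(\eee-1)^2/(\eee(1+(\eee-1)z))$ is decreasing. It follows that
$$
\eee f(z)\geq2z-z^2\geq\frac{2z}{1+z}=1-\alpha .
$$
Consequently, $\Sigma:=\sum_\sigma\ind_{E_\sigma}$ satisfies
$$
\frac{\E\Sigma^2}{(\E\Sigma)^2}\leq\eee^{o(d)}\sum_{j=0}^k\binom kjN^{-j}\exp\Big\{\frac{jd}{2\eee k}\Big\}\leq2^k\eee^{o(d)} .
$$
Thus $\min_\sigma\|S_\sigma\|\leq\sqrt{d/\eee}$ with probability at least $2^{-k}\eee^{-o(d)}$. This minimum is a $1$-Lipschitz function of $A$. By Gaussian concentration it is at most $\sqrt{d/\eee}+2\sqrt k$ with high probability. The corresponding centroid has norm less than $R:=\sqrt{2L/(\eee b)}+3$.

\medskip\noindent\textsc{Step 2: A large ball.}
A half-space at distance $R$ from the origin has Gaussian measure $p=\delta^{1/(\eee b)+o(1)}$ as $\delta\to0$. By the $\eps$-net theorem~\cite{BEHW}, the probability that some such half-space contains none of the $X_i$ is at most
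$$
2\Big(\frac{2\eee n}{d+1}\Big)^{d+1}2^{-pn/2}.
$$
Since $\eee b>1$, this tends to $0$ as $n\to\infty$ for every sufficiently small $\delta$. So, with high probability, $\conv\{X_1,\ldots,X_n\}$ contains the ball of radius $R$ about the origin, and the centroid from Step~1 is an interior point. \hfill$\Box$

\section{Auxiliary lemmas}\label{sec:aux}

\subsection{Evaluation of a cavity term}

\begin{lemma}\label{lem:cavity}
Let $\cU$ be a family of functions on $\R$, equicontinuous on compact sets, with $-C(1+y^2)\leq f(y)\leq C(1+|y|)$ for all $f\in\cU$. For every $\eps>0$ there is $\eta>0$ with the following property. If $\mathfrak d(\Gamma)\leq\eta$, then some profile $\zeta$ with values below $1$ satisfies
$$
\sup_{f\in\cU}\big|\Gamma[f]-V_\zeta f\big|\leq\eps,\qquad\int_0^1\big|\zeta(q)-\E\langle\ind_{\{R_{12}\leq q\}}\rangle\big|\,\dd q\leq\eps .
$$
\end{lemma}

\begin{proof}
By~\eqref{eq:cascade}, $V_\zeta f=\E\log\sum_\alpha v_\alpha\eee^{f(y_\alpha)}$, where $(y_\alpha)$ is a centred Gaussian field with covariance $q_{\alpha\wedge\alpha'}$. So $\Gamma[f]$ and $V_\zeta f$ both have the form $\E\log\langle\eee^{f(y)}\rangle$, with $y$ a Gaussian field of unit variance that is independent of the measure.

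The function $x\mapsto\log(1+\eee^{-B}/x)$ is convex. Replacing $f$ by $\max\{f,-B\}$ therefore changes such an expression by at most $\E\log(1+\eee^{-B-f(Z)})$. Truncating next from above at $B'$ changes it by at most $\eee^B\E(\eee^{f(Z)}-\eee^{B'})_+$. Both errors can be made small, uniformly over $\cU$ and over all measures. For two functions $f,\tilde f$ with values in $[-B,B']$, the expressions differ by at most $\eee^{B+B'}\E|f(Z)-\tilde f(Z)|$. By the Arzel\`a--Ascoli theorem, it suffices to treat a finite family of bounded continuous functions.

Suppose the assertion fails along a sequence with $\mathfrak d(\Gamma_i)\to0$, and pass to a subsequence whose overlap arrays converge in law. For bounded continuous $f$, the moment $\E\langle\eee^{f(y)}\rangle^k$ is the mean of a bounded continuous function of $(R_{ij})_{i,j\leq k}$. Approximating the logarithm uniformly by polynomials, we see that $\E\log\langle\eee^{f(y)}\rangle$ is continuous in the law of the overlap array. Proposition~\ref{prop:GG} now provides a profile that satisfies both inequalities for all large $i$, a contradiction.
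\end{proof}

\subsection{Three Gaussian identities}

\begin{lemma}\label{lem:gauss}
Let $\gamma$ be a profile and let $c>0$.
\begin{itemize}
\item[(a)] The function $f(y)=-y^2/(2c)$ satisfies $V_\gamma f=-J(\gamma,c)$. Hence $V_\gamma(\beta f)=-\beta J(\beta\gamma,c)$.
\item[(b)] Let $f$ be bounded and put $\Lambda(y):=V_\gamma(f^c(y+\cdot))$. For $b,\mu\in\R$, the function $\tilde f(x):=f(x-b)+\mu x$ satisfies
$$
V_\gamma(\tilde f^c)=\Lambda\big(\mu\Delta(0)-b\big)+\mu^2\Delta(0)/2 .
$$
\item[(c)] Let $|f(x)|\leq C(1+|x|)$, and let $Y=Y_1+\ldots+Y_r$ be as in~\eqref{eq:width} with $n=1$. Then
$$
\E^\gamma\sup_{x\in\R}\Big(f(x)+xY-\frac{x^2}{2c}\Big)=V_\gamma(f^c)+J(\gamma,c).
$$
\end{itemize}
\end{lemma}

\begin{proof}
Write $\Delta_l=\Delta(q_l)$, $s_l=q_l-q_{l-1}$ and $J_l=\frac12\int_{q_l}^1\dd q/\Delta(q)$. Then
$$
\Delta_r=c,\qquad\Delta_{l-1}=\Delta_l+\gamma_ls_l,\qquad J_{l-1}-J_l=\frac1{2\gamma_l}\log\frac{\Delta_{l-1}}{\Delta_l}.
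$$
In (b) and (c), put $f_r:=f^c$ and $f_{l-1}(y):=\gamma_l^{-1}\log\E\exp\{\gamma_lf_l(y+\sqrt{s_l}Z)\}$. We claim that the $l$th stage of the nested mean, as a function of $y=Y_1+\ldots+Y_l$, is
\begin{align*}
&-\frac{y^2}{2\Delta_l}-J_l&&\text{in (a)},\\
&f_l(y+\mu\Delta_l-b)+\mu y+\frac{\mu^2\Delta_l}2&&\text{in (b)},\\
&f_l(\Delta_ly)+\frac{\Delta_ly^2}2+J_l&&\text{in (c)}.
\end{align*}
For $l=r$ this follows by completing the square, and so does the step from $l$ to $l-1$ in (a) and (b). In (c), the variance of $Y_l$ is $s_l/(\Delta_l\Delta_{l-1})$. Weight the law of $y'=y+Y_l$ by $\exp(\gamma_l\Delta_ly'^2/2)$. The resulting measure has total mass
$$
(\Delta_{l-1}/\Delta_l)^{1/2}\exp(\gamma_l\Delta_{l-1}y^2/2),
$$
and after normalization $\Delta_ly'$ has law $N(\Delta_{l-1}y,s_l)$. This is the induction step in (c). Setting $l=0$ and $y=0$ proves the lemma.
\end{proof}

\begin{thebibliography}{99}\small

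\bibitem{ASS} M.~Aizenman, R.~Sims, S.~Starr. Extended variational principle for the Sherrington--Kirkpatrick spin-glass model. \emph{Phys. Rev. B} 68 (2003).

\bibitem{ALMT} D.~Amelunxen, M.~Lotz, M.~McCoy, J.~Tropp. Living on the edge: phase transitions in convex programs with random data. \emph{Inf. Inference} 3 (2014).

\bibitem{BHRS} I.~B\'ar\'any, D.~Hug, M.~Reitzner, R.~Schneider. Random points in halfspheres. \emph{Random Structures Algorithms} 50 (2017).

\bibitem{BEHW} A.~Blumer, A.~Ehrenfeucht, D.~Haussler, M.~Warmuth. Learnability and the Vapnik--Chervonenkis dimension. \emph{J. ACM} 36 (1989).

\bibitem{Don} D.~Donoho. High-dimensional centrally symmetric polytopes with neighborliness proportional to dimension. \emph{Discrete Comput. Geom.} 35 (2006).

\bibitem{DT05} D.~Donoho, J.~Tanner. Neighborliness of randomly projected simplices in high dimensions. \emph{Proc. Natl. Acad. Sci. USA} 102 (2005).

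\bibitem{DT09} D.~Donoho, J.~Tanner. Counting faces of randomly projected polytopes when the projection radically lowers dimension. \emph{J. Amer. Math. Soc.} 22 (2009).

\bibitem{DT10} D.~Donoho, J.~Tanner. Counting the faces of randomly-projected hypercubes and orthants, with applications. \emph{Discrete Comput. Geom.} 43 (2010).

\bibitem{FR} S.~Foucart, H.~Rauhut. \emph{A Mathematical Introduction to Compressive Sensing}. Birkh\"auser, 2013.

\bibitem{FW} H.~Fu, S.~Wang. Log-concavity of conic intrinsic volumes. arXiv:2607.17278.

\bibitem{Gale} D.~Gale. Neighboring vertices on a convex polyhedron. In \emph{Linear Inequalities and Related Systems}, Princeton University Press, 1956.

\bibitem{GD} E.~Gardner, B.~Derrida. Optimal storage properties of neural network models. \emph{J. Phys. A} 21 (1988).

\bibitem{GKT} T.~Godland, Z.~Kabluchko, C.~Th\"ale. Random cones in high dimensions I: Donoho--Tanner and Cover--Efron cones. \emph{Discrete Anal.} (2022).

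\bibitem{Gordon} Y.~Gordon. On Milman's inequality and random subspaces which escape through a mesh in $\R^n$. \emph{Lecture Notes in Math.} 1317, Springer, 1988.

\bibitem{Guerra} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003).

\bibitem{GR} G.~Gy\"orgyi, P.~Reimann. Parisi phase in a neuron. \emph{Phys. Rev. Lett.} 79 (1997).

\bibitem{HS} D.~Hug, R.~Schneider. Threshold phenomena for random cones. \emph{Discrete Comput. Geom.} 67 (2022).

\bibitem{Kab20} Z.~Kabluchko. Expected $f$-vector of the Poisson zero polytope and random convex hulls in the half-sphere. \emph{Mathematika} 66 (2020).

\bibitem{Kab26} Z.~Kabluchko. Central limit theorems for conic intrinsic volumes and Wiener chaos analysis of convex cones. arXiv:2611.39126.

\bibitem{KMTT} Z.~Kabluchko, A.~Marynych, D.~Temesvari, C.~Th\"ale. Cones generated by random points on half-spheres and convex hulls of Poisson point processes. \emph{Probab. Theory Related Fields} 175 (2019).

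\bibitem{KTZ} Z.~Kabluchko, C.~Th\"ale, D.~Zaporozhets. Beta polytopes and Poisson polyhedra: $f$-vectors and angles. \emph{Adv. Math.} 374 (2020).

\bibitem{LP} G.~Last, M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2017.

\bibitem{MZ} A.~Montanari, K.~Zhou. Which exceptional low-dimensional projections of a Gaussian point cloud can be found in polynomial time? Preprint, 2024.

\bibitem{Mou} J.-C.~Mourrat. Nonconvex interactions in mean-field spin glass models. \emph{Probab. Math. Phys.} 2 (2021).

\bibitem{PanU} D.~Panchenko. The Parisi ultrametricity conjecture. \emph{Ann. of Math.} 177 (2013).

\bibitem{Pan} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{Pisier} G.~Pisier. \emph{The Volume of Convex Bodies and Banach Space Geometry}. Cambridge University Press, 1989.

\bibitem{ST} M.~Shcherbina, B.~Tirozzi. Rigorous solution of the Gardner problem. \emph{Comm. Math. Phys.} 234 (2003).

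\bibitem{Sto13} M.~Stojnic. Lifting $\ell_1$-optimization strong and sectional thresholds. Preprint, 2013.

\bibitem{Sto23} M.~Stojnic. Fully lifted random duality theory. Preprint, 2023.

\end{thebibliography}

\end{document}
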